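# Uniqueness of $SO(k)\times SO(n-k+1)$-invariant ancient ovals of the Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Daskalopoulos, Du, Sesum and Zhao proved that all $SO(k)\times SO(n-k+1)$-invariant ancient ovals with tangent flow $\mathbb R^k\times S^{n-k}$ at $-\infty$ have the same leading asymptotics. We prove that they are all the same flow, up to isometry, time translation and parabolic rescaling, for every $n\ge4$ and $2\le k\le n-2$. This classifies the $\kappa$-solutions on $S^n$ with this symmetry. We also find the sharp asymptotics of the second warping function.

## 1. Introduction

A *$\kappa$-solution* is a complete ancient Ricci flow that has bounded curvature on compact time intervals, nonnegative curvature operator and positive scalar curvature, and is $\kappa$-noncollapsed at all scales. An *ancient oval* is a compact, simply connected, non-self-similar $\kappa$-solution whose tangent flow at $-\infty$ is a cylinder $\mathbb R^k\times S^{n-k}$. We call it a *symmetric $k$-oval* if it is invariant under $SO(k)\times SO(n-k+1)$, with the second group rotating the spherical factor. All flows are extended to their maximal time.

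**Previous results.** For $k=1$, ancient ovals are unique, by work of Brendle–Daskalopoulos–Sesum [BDS], Brendle–Daskalopoulos–Naff–Sesum [BDNS] and Hebbar [He]. For $k\ge2$ the following is known.

* Buttsworth [Bu] and Haslhofer [Ha] constructed ovals with $(n,k)=(4,2)$. Bamler and Lai [BL] constructed families in all dimensions.
* Daskalopoulos, Du, Sesum and Zhao [DDSZ] found the leading asymptotics of symmetric $k$-ovals. They also showed that one of the two warping functions determines the other. They left uniqueness to future work.
* Without assuming symmetry, Bamler and Lai [BL] found a finite-dimensional invariant that determines the flow in the cylindrical region to every polynomial order in $1/\log|t|$. As they point out, this does not give a classification.

The mean curvature flow analogue of our problem was solved by Du and Haslhofer [DH]. The recent classifications of Deng [De] and Fang [Fa] concern four-dimensional steady solitons.

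**New results.** Throughout, $n\ge4$ and $2\le k\le n-2$, and we put $p=k-1$ and $q=n-k$.

**Theorem 1.** *Any two $n$-dimensional symmetric $k$-ovals coincide up to a time-independent diffeomorphism, a time translation and a parabolic rescaling.*

**Corollary 2.** *Up to these transformations there is exactly one symmetric $k$-oval $\mathcal O_{n,k}$. The $\kappa$-solutions on $S^n$ that are invariant under the standard action of $SO(k)\times SO(n-k+1)$ are the shrinking round sphere, $\mathcal O_{n,k}$ and, if $k\ge3$, $\mathcal O_{n,n-k+1}$. In particular, Buttsworth's solution is the $O(2)\times O(3)$-invariant member of Haslhofer's family.*

A symmetric $k$-oval has the form
$$g(t)=dz^2+F(z,t)^2g_{S^p}+G(z,t)^2g_{S^q},\qquad 0\le z\le d(t).\tag{1.1}$$
The expansions in [DDSZ] concern $G$. We obtain the one for $F$.

**Theorem 3.** *Put $s=z/(2\sqrt{|t|\log|t|})$ and fix $s_0<1$. As $t\to-\infty$, uniformly for $0<s\le s_0$,*
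$$1-F_z=\frac{q+o(1)}{4\log|t|}\,\frac{s^2}{1-s^2},\qquad z-F=\frac{q+o(1)}2\sqrt{\frac{|t|}{\log|t|}}\,(\operatorname{artanh}s-s).$$

**Method.** We follow [ADS, BDS] in splitting the oval into two regions, removing two modes by a degree argument, and treating the neutral mode by an ODE. Three features let us handle the coupled system.

1. In the cylindrical region we use $F$ as the coordinate. This removes all nonlocal terms.
2. In the cap we use $G$ as the coordinate, as in [BDS, DDSZ]. The equation for $1/|G_z|$ is then of fast-diffusion type. The classical argument with Kato's inequality gives a weighted $L^1$ contraction, which needs no information about the Bryant soliton.
3. The two cutoffs are placed so that their combined error is exponentially small. Powers of $\log|t|$ lost in changing coordinates are then harmless.

## 2. Preliminaries

Write $T=\log|t|$, $\tau=-T$, $\xi=z/\sqrt{|t|}$ and $\varphi(\xi)=\xi^2-2k$. Define $\bar u(\xi,\tau)$ by $G^2=2(q-1)|t|e^{2\bar u}$. The phrase "in units $|t|=1$" means that lengths at the time considered are divided by $\sqrt{|t|}$, while $T$ keeps its value.

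We quote the following results.

**(A)** [DDSZ, Theorem 1.4, §2.1, §3.2]. A symmetric $k$-oval is a flow on $S^n$ with positive curvature operator, of the form (1.1). About $z=0$, $F$ is odd, $G$ is even and $F_z(0)=1$. About $z=d$, $F$ is even, $G$ is odd and $G_z(d)=-1$. As $t\to-\infty$, $F/\sqrt{|t|}\to\xi$ and $\bar u\to0$ in $C^\infty_{loc}[0,\infty)$. Moreover, a non-round invariant $\kappa$-solution on $S^n$ is a symmetric $k$-oval or, if $k\ge3$, a symmetric $(q+1)$-oval with the roles of $F$ and $G$ exchanged.

**(B)** [DDSZ, Theorem 1.5, §§6.1–6.2]. As $t\to-\infty$, $T\bar u\to-\varphi/8$ in $C^\infty_{loc}[0,\infty)$. For each $\sigma<2$, we have $e^{2\bar u}=1-\xi^2/(4T)+o(1)$ uniformly on $\xi\le\sigma\sqrt T$.

**(C)** [Pe, §11], [Ch, Chapter 20]. A $\kappa$-solution satisfies $|\nabla \mathrm{Rm}|\le C(n,\kappa)R^{3/2}$.

Put
$$b=F_z,\qquad P=-G_z,\qquad \psi=F_z/F,\qquad \gamma=G_z/G .$$
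The eigenvalues of the curvature operator are $-F_{zz}/F$, $-G_{zz}/G$, $-\psi\gamma$, $(1-P^2)/G^2$ and, if $p\ge2$, $(1-b^2)/F^2$. Their $z$-derivatives are components of $\nabla\mathrm{Rm}$. On an oval, $F$ and $G$ are therefore strictly concave, and $0<b,P<1$ for $0<z<d$.

**Lemma 4.** $R\le C\min(F,G)^{-2}$.

*Proof.* Let $\ell=\min(F,G)$ at an interior point $z_0$. On the interval $|z-z_0|\le\ell/2$ we have $F,G\ge\ell/2$. Since $\int|F_{zz}|\,dz$ and $\int|G_{zz}|\,dz$ are at most $1$, the integral of $R$ over this interval is at most $C/\ell$. By (C), $R\ge R(z_0)/4$ within distance $cR(z_0)^{-1/2}$ of $z_0$. Hence $R(z_0)\min(\ell,R(z_0)^{-1/2})\le C/\ell$, which gives the claim. ∎

Let $\Box=\partial_t-\Delta$ be the heat operator of the flow. The Ricci flow equations are
$$\Box\log F=-\frac{p-1}{F^2},\qquad \Box\log G=-\frac{q-1}{G^2}.\tag{2.1}$$
Invariant functions satisfy $\Box f_z=(\Box f)_z-(p\psi^2+q\gamma^2)f_z$. It follows that
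$$\begin{aligned}\Box b&=-2\psi b_z+(p-1)\frac{b(1-b^2)}{F^2}-q\gamma^2b,\\ \Box P&=-2\gamma P_z+(q-1)\frac{P(1-P^2)}{G^2}-p\psi^2P,\\ \Box\psi&=2(p-1)\frac{\psi}{F^2}-(p\psi^2+q\gamma^2)\psi .\end{aligned}\tag{2.2}$$
Let $J=\int_0^z\mathrm{Ric}(\partial_z,\partial_z)\,dz\ge0$. A fixed point of the manifold moves by $\dot z=-J$. In the coordinates $(z,t)$, $(F,t)$ and $(G,t)$, respectively, $\Box$ equals
$$\begin{gathered}\partial_t-\partial_z^2-(p\psi+q\gamma+J)\partial_z,\\ \partial_t-b^2\partial_F^2-\frac{p-1+b^2}F\partial_F,\qquad \partial_t-P^2\partial_G^2-\frac{q-1+P^2}G\partial_G .\end{gathered}\tag{2.3}$$
Finally, $\mathcal A_j=\partial_x^2+(\frac jx-\frac x2)\partial_x$ denotes the Ornstein–Uhlenbeck operator on radial functions on $\mathbb R^{j+1}$. We also use it in the variable $\xi$.

## 3. Estimates for one oval

All statements in this section are for $T$ sufficiently large.

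**Lemma 5.** *For each $\sigma<2$, on $\xi\le\sigma\sqrt T$,*
$$|\bar u|\le \frac{C(1+\xi^2)}T,\qquad |\bar u_\xi|\le \frac{C\xi}T,\qquad 0\le1-b\le \frac{C\xi^2}{T^2}.$$

*Proof.* The function $\bar u$ is concave and decreasing in $\xi$. By (B) with a larger $\sigma$, we have $|\bar u|\le C$ and $|\bar u_\xi|+P\le C/\sqrt T$. This proves the first two bounds for $\xi\ge\sqrt T/2$. For $\xi\le1$ they follow directly from (B).

At fixed $z$, we have $G_t=G_{zz}+(p\psi+J)G_z-(q-1)(1-P^2)/G$. Thus
$$(G^2)_t\le-2(q-1)(1-P^2).\tag{3.1}$$
Suppose $1\le\xi\le\sqrt T$, and define $t'\ge t$ by $z^2=|t'|\log|t'|$. Then $|t'|\ge|t|/T$, so $\log|t'|\ge T/2$ and $|t'|\le2z^2/T$. At this $z$ we have $P^2\le C/T$ throughout $[t,t']$. Integrating (3.1) gives
$$G(z,t)^2\ge2(q-1)(1-C/T)(|t|-|t'|).$$
Since $|\bar u|\le C$, this implies $\bar u\ge-C\xi^2/T$. Also $\bar u\le\bar u(0,\tau)\le C/T$. For $1\le\xi\le\sqrt T/2$, concavity now gives $|\bar u_\xi|\le(\bar u(\xi)-\bar u(2\xi))/\xi\le C\xi/T$.

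For the last bound, consider the smooth even function $y=(1-b)/\xi^2$. It is bounded, by (A). By (2.2) and (2.3),
$$\mathcal Py:=y_\tau-\mathcal A_{p+2}y-\beta y_\xi+(1+\omega-2\beta/\xi)y=qb\,\bar u_\xi^2/\xi^2,\tag{3.2}$$
where, in units $|t|=1$,
$$\beta=(p-2)\Big(\psi-\frac1\xi\Big)+q\gamma+J,\qquad \omega=(p-1)\Big(\frac{b(1+b)}{F^2}-\frac2{\xi^2}\Big).$$

The functions $\beta$, $\beta/\xi$ and $\omega$ tend to zero uniformly on $\xi\le\sigma\sqrt T$. On $\xi\le L$ this follows from (A) and parity. On $\xi\ge L$ we have $F\ge L/2$, so
$$\psi\le2/L,\qquad |\omega|\le C/L^2,\qquad J(\xi)\le J(L)+2p/L+CP,$$
and $L$ is arbitrary. We may therefore assume $|\beta|\le1$ and $1+\omega-2\beta/\xi\ge\frac12$.

Fix $\nu>0$ with $(p+3)\nu^2+\nu\le\frac12$. For $c,c'>0$, the function
$$\bar y=2cT^{-2}+e^{-\nu\sigma\sqrt T}\cosh(\nu\xi)+c'e^{T/2}$$
satisfies $\mathcal P\bar y\ge cT^{-2}$. It is at least $\frac12$ at $\xi=\sigma\sqrt T$, and it tends to infinity as $\tau\to-\infty$. Apply the maximum principle on balls in $\mathbb R^{p+3}$ and let $c'\to0$. For every bounded smooth even $f$ with $f\le\frac12$ at $\xi=\sigma\sqrt T$, we obtain
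$$\mathcal Pf\le cT^{-2}\quad\Longrightarrow\quad f\le2cT^{-2}+e^{\nu(\xi-\sigma\sqrt T)}.\tag{3.3}$$
The right side of (3.2) is at most $CT^{-2}$. Hence $y\le CT^{-2}$ on $\xi\le\sigma'\sqrt T$ for every $\sigma'<\sigma$. As $\sigma<2$ is arbitrary, the lemma follows. ∎

**Proof of Theorem 3.** We first show that, uniformly on $\xi\le\sigma\sqrt T$,
$$\bar u_\xi=-(1+o(1))\frac{\xi}{4T-\xi^2}.\tag{3.4}$$
We argue along sequences. If $\xi$ is bounded, (3.4) follows from (B). If $\xi/\sqrt T$ is bounded below, it follows from (B) and concavity.

Suppose then that $\xi\to\infty$ and $\xi^2/T\to0$. Fix $L$, and define $t''<t<t'$ by $z^2=L^2|t''|=|t'|\log|t'|$. Throughout $[t'',t']$ the logarithm of the absolute value of time is $(1+o(1))T$.

By (3.1) and Lemma 5, the function $H=|t|(e^{2\bar u}-1)$ satisfies $H_t\le P^2\le Cz^2/(|t|T^2)$ at fixed $z$. So on any subinterval of $[t'',t']$ it increases by at most $Cz^2T^{-2}\log T=o(z^2/T)$. By (B),
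$$H(t'')=-(1-2kL^{-2}+o(1))\frac{z^2}{4T},\qquad H(t')=-(1+o(1))\frac{z^2}{4T}.$$
Since $L$ is arbitrary, $\bar u=-(1+o(1))\xi^2/(8T)$. The concave functions $\rho\mapsto T\xi^{-2}\bar u(\rho\xi)$ thus converge to $-\rho^2/8$. Their derivatives at $\rho=1$ converge too, which proves (3.4).

The function $y_*=q/(4T(4T-\xi^2))$ satisfies $\frac\xi2\partial_\xi y_*+y_*=q/(4T-\xi^2)^2$. All other terms of $\mathcal Py_*$ are $o(T^{-2})$. By (3.2) and (3.4), $\mathcal P(y-y_*)=o(T^{-2})$. Applying (3.3) to $\pm(y-y_*)$, with a larger $\sigma$, gives $y=(1+o(1))y_*$. This is the first formula of Theorem 3. The second follows by integration. ∎

### The coordinate $F$

Put $x=F/\sqrt{|t|}$, and define smooth even functions of $x$ by
$$u(x,\tau)=\bar u(\xi,\tau),\qquad U=b^2=1-x^2K,\qquad \Lambda=K+\tfrac x2K_x=-|t|F_{zz}/F.$$
Then $U_x=-2x\Lambda$. By (2.1) and (2.2), the function $\tilde K=(1-b^2)/F^2$ satisfies
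$$\Box\tilde K=2\psi\tilde K_z+2(F_{zz}/F)^2+2(p-1)\tilde K^2+2q\psi^2\gamma^2 .$$
So (2.3) gives the local system
$$\begin{aligned}u_\tau&=Uu_{xx}+\Big(\frac{p-1+U}x-\frac x2\Big)u_x+\frac{1-e^{-2u}}2,\\ K_\tau&=UK_{xx}+\Big(\frac{p-1+3U}x-\frac x2\Big)K_x-K+2\Lambda^2+2(p-1)K^2+2qU^2\frac{u_x^2}{x^2}.\end{aligned}\tag{3.5}$$

For each $\sigma<2$, the following hold on $x\le\sigma\sqrt T$.

* **(P1)** $Tu\to-\varphi/8$ locally uniformly, and $e^{2u}=1-x^2/(4T)+o(1)$ uniformly.
* **(P2)** $|u|\le C(1+x^2)/T$, $\ |u_x|\le Cx/T$, and $0\le K\le C/T^2$.
* **(P3)** $0\le\Lambda\le o(1)$ and $|\Lambda_x|+|u_{xx}|\le o(1)(1+x)$, uniformly.

Indeed, Lemma 5 gives $x=\xi(1+O(\xi^2/T^2))$, so (P1) and (P2) follow from (B) and Lemma 5.

For (P3), the functions $\Lambda$, $\Lambda_x$ and $u_{xx}=\bar u_{\xi\xi}/b^2+x\Lambda\bar u_\xi/b^3$ tend to zero locally uniformly, by (A). They are bounded on $x\ge1$, by Lemmas 4 and 5 and (C). This gives the second bound. The first follows because $\Lambda\ge0$ is uniformly Lipschitz and
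$$\int_0^x2\rho\,\Lambda(\rho)\,d\rho=x^2K\le Cx^2/T^2\le C/T.\tag{3.6}$$

### The coordinate $G$

Regard $P$, $V=1/P$, $\psi$ and $F$ as functions of $r=G$ and $t$. Near $r=0$, $P$ is smooth and even with $P(0)=1$, and $\psi$ is smooth and odd. Also $(\log F)_r=-V\psi$.

Put $\mathcal D=\partial_r^2+r^{-1}\partial_r-qr^{-2}$. By (2.2) and (2.3),
$$V_t=-P_{rr}+\frac{P_r}r+(q-1)\frac P{r^2}+(q-1)\Big(\frac Vr\Big)_r+pV\psi^2,\tag{3.7}$$
$$\psi_t=P^2\mathcal D\psi+\frac{q-1}r\psi_r-p\psi^3+2(p-1)\frac\psi{F^2}.\tag{3.8}$$

**Lemma 6.** *In units $|t|=1$, for $0<r\le\frac12$,*
$$F\ge\sqrt T,\quad 0\le\psi\le T^{-1/2},\quad 1\le V\le C\sqrt T,\quad 0\le-rP_r\le CV,\quad |P^2\mathcal D\psi|\le Cr^{-3}.$$
*Here $C$ depends only on $n$ and $\kappa$.*

*Proof.* By (P1), $G>1$ at $x=\sqrt T$. So $F\ge\sqrt T$ and $\psi\le T^{-1/2}$ wherever $G\le1$. By (P1) and (P2), $G$ drops from $5/4$ to $1$ within arclength $4\sqrt T$. By concavity, $V\le16\sqrt T$ wherever $G\le1$.

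Fix a point with $G=r$. Within arclength $r/2$ of it, Lemma 4, (C) and the identity $\psi_z=F_{zz}/F-\psi^2$ give
$$r|P_z|+r^2|P_{zz}|+r^2|\psi_z|+r^3|\psi_{zz}|\le C.$$
In particular, $-rP_r=rVP_z$ lies in $[0,CV]$.

If $0\le f\le1$ and $|f_{zz}|\le Cr^{-2}$ on this interval, then Taylor's formula with step $r\sqrt f/2$ gives $|f_z|\le C\sqrt f/r$ at its center. Applying this to $P$ and to $r\psi$, we get
$$|P_z\psi_z|/P\le Cr^{-3}\sqrt{r\psi V}\le Cr^{-3}.$$
The last claim now follows from
$$P^2\mathcal D\psi=\psi_{zz}-\frac{P_z\psi_z}P-\frac{P\psi_z}r-\frac{qP^2\psi}{r^2}.\qquad∎$$

## 4. Normalization

Let $g_1$ and $g$ be symmetric $k$-ovals, both $\kappa$-noncollapsed. We fix a constant $\theta=\theta(n,\kappa)\in(0,\frac1{20}]$, whose value is specified in the proof of Proposition 8. Define $2>\sigma_1>\dots>\sigma_7>0$ by
$$2(q-1)(1-\sigma_j^2/4)=(j\theta)^2.$$

Let $\delta>0$ be small, let $\tau_0=-T_0$, and let $(s_1,s_2)\in[-\delta,\delta]^2$. Put
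$$g_2(t)=e^\lambda g\big(e^{-\lambda}(t-h)\big),\qquad h=s_1e^{T_0}/T_0,\qquad\lambda=s_2T_0 .$$
With $\varrho=1+h/|t|$ and $T'=T-\lambda+\log\varrho$, the metric $|t|^{-1}g_2(t)$ equals $\varrho\, e^{-T'}g(-e^{T'})$. In particular,
$$u_2(x,\tau)=u(x/\sqrt\varrho,-T')+\tfrac12\log\varrho .\tag{4.1}$$

For $\tau\le\tau_0$ we have $|\varrho-1|\le\delta/T$ and $|T'/T-1|\le2\delta$. Hence (P1)–(P3) hold for $g_2$ on $x\le\sigma_1\sqrt T$ with uniform constants, up to additional errors $O(\delta)$ in (P1). The proof of Lemma 6 applies to $g_2$ as well.

From now on $\tau\le\tau_0$, and we use these conventions.

* Constants $C$ are independent of $\delta$ and $\tau_0$.
* The symbol $\varepsilon$ denotes a positive number, changing from line to line, that can be made arbitrarily small by taking $\delta$ small and then $T_0$ large.
* The notation $f\lesssim f'$ means $f\le CT^Cf'$.

Let $\chi=\chi_0(x/\sqrt T)$, where $\chi_0$ is a smooth cutoff with $\chi_0=1$ on $[0,\sigma_3]$, $\chi_0=0$ on $[\sigma_2,\infty)$ and $\chi_0'^2\le C\chi_0$. Put
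$$w=u_1-u_2,\qquad v=K_1-K_2,\qquad\hat w=\chi w,\qquad\hat v=\chi v.$$

Let $\langle\cdot,\cdot\rangle_j$ and $|\cdot|_j$ be the inner product and norm of $L^2((0,\infty),x^je^{-x^2/4}dx)$, and put $\|f\|_j^2=|f|_j^2+|f_x|_j^2$. Then
$$|xf|_j+\sup_{x\ge1}|f|x^{j/2}e^{-x^2/8}\le C\|f\|_j .\tag{4.2}$$
The first bound follows from $|xf|_j^2=2(j+1)|f|_j^2+4\langle xf,f_x\rangle_j$. The second then follows from the one-dimensional Sobolev inequality.

The operator $\mathcal A_p+1$ has simple eigenvalues $1,0,-1,\dots$, and its first two eigenfunctions are $1$ and $\varphi$. Decompose orthogonally
$$\hat w=a_+(\tau)+a(\tau)\varphi+w_- .$$

**Lemma 7.** *If $\delta$ is small and $T_0$ is large depending on $\delta$, then $(s_1,s_2)$ can be chosen so that $a_+(\tau_0)=a(\tau_0)=0$.*

*Proof.* By (4.1), (P1), (P2) and dominated convergence,
$$T_0\hat w(\cdot,\tau_0)\to-\frac{s_1}2+\frac{s_2}{8(1-s_2)}\varphi$$
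in $|\cdot|_p$ as $T_0\to\infty$, uniformly on $[-\delta,\delta]^2$. So $a_+(\tau_0)$ has opposite signs on the sides $s_1=\pm\delta$, and $a(\tau_0)$ has opposite signs on the sides $s_2=\pm\delta$. Both are continuous in $(s_1,s_2)$. The Poincaré–Miranda theorem gives a common zero. ∎

Fix this choice, and define
$$\mathcal N(\tau)=\|\hat w\|_p+\|\hat v\|_{p+2},\qquad [f]=\sup_{\tau\le\tau_0}\Big(\int_{\tau-1}^\tau f^2\Big)^{1/2}.$$
The functions $w$, $w_x$, $v$ and $xv_x=2(\Lambda_1-\Lambda_2-v)$ are bounded. So $\mathcal N$ is bounded and $[\mathcal N]<\infty$. We will show that $[\mathcal N]=0$.

## 5. An $L^1$ contraction in the cap

Compare the two flows at the same $(r,t)$, and put
$$X=V_1-V_2,\qquad W=\psi_1-\psi_2,\qquad\Phi=\log(F_1/F_2).$$
Let $\zeta=\zeta_0(r/\sqrt{|t|})$, where $\zeta_0$ is a smooth cutoff equal to $1$ on $[0,5\theta]$ and to $0$ on $[6\theta,\infty)$. Define
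$$A=\int\zeta r|X|\,dr,\qquad B=\int\zeta r^2V_1|W|\,dr,\qquad\mathcal E=\frac{A+c_*T^{-1/2}B}{|t|},$$
where $c_*=c_*(n,\kappa)>0$ is chosen below. Both $A$ and $B$ scale like time. In units $|t|=1$, put
$$\mathcal S=\int_{5\theta}^{6\theta}(|X|+|W|+|\Phi|)\,dr .$$

**Proposition 8.** *For all $\tau\le\tau_0$,*
$$\mathcal E(\tau)\le C\int_{-\infty}^\tau e^{-2(\tau-s)}\mathcal S(s)\,ds .$$

*Proof.* We compute time derivatives in units $|t|=1$. In this proof, constants that depend on $\theta$ are written $C_\theta$. Put
$$D_A=\int\zeta\frac{|X|}r\,dr,\qquad D_B=\int\zeta V_1|W|\,dr.$$
We use Kato's inequality $\operatorname{sgn}(f)f_{rr}\le|f|_{rr}$ in the sense of distributions. Boundary terms at $r=0$ vanish, because $X$ and $W$ are smooth with $X=O(r^2)$ and $W=O(r)$.

*Step 1: the estimate for $A$.* The function $Y=P_2-P_1=P_1P_2X$ has the same sign as $X$. So (3.7) gives
$$|X|_t\le|Y|_{rr}-\frac{|Y|_r}r-(q-1)\frac{|Y|}{r^2}+(q-1)\Big(\frac{|X|}r\Big)_r+p\psi_2^2|X|+p(\psi_1+\psi_2)V_1|W| .$$
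Multiply by $r\zeta$ and integrate. The expression $r|Y|_{rr}-|Y|_r=(r|Y|_r-2|Y|)_r$ is a total derivative. Since $|Y|\le|X|$, all terms containing derivatives of $\zeta$ are bounded by $C_\theta\mathcal S$ after integration by parts. Using $q\ge2$ and Lemma 6, we get
$$A_t\le-(1-p/T)D_A+12p\theta\,T^{-1/2}D_B+C_\theta\mathcal S.\tag{5.1}$$

*Step 2: the estimate for $B$.* Since $\psi_i\ge0$, we have $\operatorname{sgn}(W)(\psi_1^3-\psi_2^3)\ge\psi_1^2|W|$. So (3.8) gives
$$|W|_t\le P_1^2\mathcal D|W|+\frac{q-1}r|W|_r-p\psi_1^2|W|+\Sigma,$$
where
$$\Sigma=|P_1^2-P_2^2|\,|\mathcal D\psi_2|+2(p-1)\big|\psi_1F_1^{-2}-\psi_2F_2^{-2}\big|.$$
Combining this with (3.7) for $V_1$ gives an inequality in divergence form:
$$(V_1|W|)_t\le\Big((P_1|W|)_r-2P_{1,r}|W|+\frac{P_1+(q-1)V_1}r|W|\Big)_r+V_1\Sigma .$$

Multiply by $r^2\zeta$ and integrate by parts. By Lemma 6, the terms containing derivatives of $\zeta$ are at most $C_\theta\sqrt T\,\mathcal S$. The coefficient of $\zeta|W|$ is
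$$2P_1+4rP_{1,r}-2P_1-2(q-1)V_1\le-2V_1 .$$

To bound the source, note that $V_1|P_1^2-P_2^2|\le2V_2P_2^2|X|$ and $V_1\psi_1\le C$. Lemma 6 therefore gives
$$r^2V_1\Sigma\le C_0\sqrt T\,\frac{|X|}r+\frac CT\big(V_1|W|+r^2|\Phi|\big),\qquad C_0=C_0(n,\kappa).$$
Moreover,
$$|\Phi_r|=|V_1\psi_1-V_2\psi_2|\le V_1|W|+|X|.\tag{5.2}$$
One integration by parts then gives $\int\zeta r^2|\Phi|\,dr\le D_A+D_B+C_\theta\mathcal S$. Altogether,
$$B_t\le-2D_B+C_0\sqrt T\,D_A+\frac CT(D_A+D_B)+C_\theta\sqrt T\,\mathcal S.\tag{5.3}$$

*Step 3: combining the estimates.* Take $c_*=1/(4C_0)$ and $\theta=\min\{\frac1{20},\frac{c_*}{12p}\}$. We have $A\le36\theta^2D_A$ and $B\le36\theta^2D_B$. For large $T$, (5.1) and (5.3) give
$$\begin{aligned}(A+c_*T^{-1/2}B)_t&\le-\tfrac12(D_A+c_*T^{-1/2}D_B)+C_\theta\mathcal S\\&\le-3(A+c_*T^{-1/2}B)+C_\theta\mathcal S .\end{aligned}$$
Hence $\mathcal E_\tau\le-2\mathcal E+C_\theta\mathcal S$. By Lemma 6, $\mathcal E\le C\sqrt T$, so we may integrate from $-\infty$. ∎

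## 6. Passing between the two regions

The derivatives of $\chi$ are supported in $Z=[\sigma_3\sqrt T,\sigma_2\sqrt T]$. Put
$$\mathcal M=e^{-\sigma_3^2T/8}\int_Z(|w|+|w_x|+|v|)\,dx .$$

**Proposition 9.** *We have $\mathcal S\lesssim e^{\sigma_4^2T/8}\mathcal N$ and*
$$\mathcal M\lesssim e^{-(\sigma_3^2-\sigma_4^2)T/8}\,(\mathcal N+[\mathcal N]).$$

*Proof.* Use units $|t|=1$. Each $g_i$ traces a decreasing curve in the plane $(x,r)=(F,G)$. By (P1), this curve meets $x=\sigma_j\sqrt T$ at $r=j\theta+O(\varepsilon)$. Consider the two arcs with $\sigma_7\sqrt T\le x\le\sigma_1\sqrt T$. On them the curvature is bounded, $\frac12\le b\le1$, and $1\le V\lesssim1$.

The tuples $(x,u,u_x,K)$ and $(r,\log F,V,\psi)$ determine each other through
$$r=\sqrt{2(q-1)}\,e^u,\quad F=x,\quad \psi=\frac bx,\quad V=-\frac1{b\,r\,u_x},\quad b=\sqrt{1-x^2K}.$$
In the ranges just described, this change of variables and its inverse have Lipschitz constants $\lesssim1$. Along either arc, all eight quantities have derivatives of size $\lesssim1$ with respect to either $x$ or $r$.

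Let $m$ be a point of the first arc with $x\in Z$ or $r\in[5\theta,6\theta]$. Let $m'$ be the point of the second arc with the same $x$, and $m''$ the point of the second arc with the same $r$. The difference between the tuples at $m'$ and at $m''$ is $\lesssim|r(m')-r(m)|\lesssim|w|$. It is also $\lesssim|x(m'')-x(m)|\lesssim|\Phi|$. By the triangle inequality, at $m$,
$$|w|+|w_x|+|v|\ \lesssim\ |X|+|W|+|\Phi|\ \lesssim\ |w|+|w_x|+|v| .\tag{6.1}$$

If $r\in[5\theta,6\theta]$, then $1\le x\le\sigma_4\sqrt T$, and $\chi=1$ there. So (6.1) and the Cauchy–Schwarz inequality give $\mathcal S\lesssim e^{\sigma_4^2T/8}\mathcal N$. Since $\sigma_4^2/8<\frac12$, Proposition 8 then gives $\mathcal E\lesssim e^{\sigma_4^2T/8}[\mathcal N]$.

If $x\in Z$, then $r\in[\theta,4\theta]$. By (5.2), $\sup_{[\theta,6\theta]}|\Phi|\lesssim\mathcal E+\mathcal S$. So (6.1) gives
$$\int_Z(|w|+|w_x|+|v|)\,dx\lesssim\mathcal E+\mathcal S\lesssim e^{\sigma_4^2T/8}(\mathcal N+[\mathcal N]).\qquad∎$$

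Since $\sigma_3>\sigma_4$, we conclude:
$$\text{every quantity that is }\lesssim\mathcal M\text{ is at most }\varepsilon T^{-1}(\mathcal N+[\mathcal N]).\tag{6.2}$$

## 7. The cylindrical region

Put
$$E_w=\hat w_\tau-(\mathcal A_p+1)\hat w,\qquad E_v=\hat v_\tau-(\mathcal A_{p+2}-1)\hat v,$$
and let $\mathcal N_\perp=\|\hat w-a\varphi\|_p+\|\hat v\|_{p+2}$.

**Proposition 10.** *For every $\eta$ with $\|\eta\|_p<\infty$,*
$$|\langle E_w,\eta\rangle_p|\le\varepsilon(\mathcal N+[\mathcal N])\|\eta\|_p,\qquad |\langle E_v,\hat v\rangle_{p+2}|\le\varepsilon(\mathcal N+[\mathcal N])\mathcal N.\tag{7.1}$$
*Moreover,*
$$\Big|a'-\frac{2a}T\Big|\le\frac{C\mathcal N_\perp+\varepsilon(\mathcal N+[\mathcal N])}T.\tag{7.2}$$

*Proof.* Let $\mathcal B_jf=U_1\mathcal A_jf+U_{1,x}f_x$. Integration by parts gives
$$\langle(\mathcal B_j-\mathcal A_j)f,\eta\rangle_j=\langle x^2K_1f_x,\eta_x\rangle_j.\tag{7.3}$$
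Subtracting the two copies of (3.5), we find
$$\begin{aligned}w_\tau&=\mathcal B_pw+w+\alpha_1w_x+c_1w+c_2\,xv,\\ v_\tau&=\mathcal B_{p+2}v-v+\alpha_2v_x+c_3v+c_4\,w_x/x,\end{aligned}$$
where
$$\begin{aligned}\alpha_1&=(p-1)xK_1-\tfrac12x^3K_1+2x\Lambda_1,\qquad\alpha_2=\alpha_1+x(\Lambda_1+\Lambda_2),\\ c_1&=\int_0^1\big(e^{-2(su_1+(1-s)u_2)}-1\big)\,ds,\qquad c_2=-(xu_{2,x})_x,\\ c_3&=-2x\Lambda_{2,x}+2(\Lambda_1+\Lambda_2)+2(p-1)(K_1+K_2)-2q(U_1+U_2)u_{2,x}^2,\\ c_4&=2qU_1^2(u_{1,x}+u_{2,x})/x .\end{aligned}$$
By (P2) and (P3), on the support of $\chi$,
$$x^2K_1+|c_4|\le\varepsilon,\quad|\alpha_1|+|\alpha_2|+|c_2|\le\varepsilon(1+x),\quad|c_1|+|c_3|\le\varepsilon(1+x^2).\tag{7.4}$$

Multiplying the equations by $\chi$ gives
$$\begin{aligned}E_w&=(\mathcal B_p-\mathcal A_p)\hat w+\alpha_1\hat w_x+c_1\hat w+c_2\,x\hat v+\mathcal C_w,\\ E_v&=(\mathcal B_{p+2}-\mathcal A_{p+2})\hat v+\alpha_2\hat v_x+c_3\hat v+c_4\hat w_x/x+\mathcal C_v .\end{aligned}$$
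The cutoff errors $\mathcal C_w$ and $\mathcal C_v$ are supported in $Z$, and
$$|\mathcal C_w|\le C(|w|+|w_x|),\qquad|\mathcal C_v+2U_1\chi_xv_x|\le C(|v|+|w|).$$

The supremum bound in (4.2) gives $|\langle\mathcal C_w,\eta\rangle_p|\lesssim\mathcal M\|\eta\|_p$. For $\mathcal C_v$, integrate by parts and use $\chi_0'^2\le C\chi_0$:
$$|\langle2U_1\chi_xv_x,\hat v\rangle_{p+2}|=\Big|\int\big(U_1\chi\chi_xx^{p+2}e^{-x^2/4}\big)_xv^2\,dx\Big|\le C\int_Z|v||\hat v|\,x^{p+2}e^{-x^2/4}dx .$$
Hence $|\langle\mathcal C_v,\hat v\rangle_{p+2}|\lesssim\mathcal M\mathcal N$, again by (4.2). Both cutoff errors are now controlled by (6.2). The other terms are controlled by (7.3), (7.4), (4.2) and the Cauchy–Schwarz inequality. This proves (7.1).

For (7.2), we use $|\varphi|_p^2\,a'=\langle E_w,\varphi\rangle_p$ and treat the five terms of $E_w$ separately. All integrals involving the coefficients are taken over the support of $\chi$.

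* The cutoff term is covered by (6.2).
* By (7.3) and (P2), $|\langle(\mathcal B_p-\mathcal A_p)\hat w,\varphi\rangle_p|\le CT^{-2}\mathcal N$.
* Applying (3.6) on unit intervals and summing gives $\langle\Lambda_1,x^2\varphi^2\rangle_p\le CT^{-2}$. Since $0\le\Lambda_1\le\varepsilon$, we get $|x\Lambda_1\varphi|_p\le\varepsilon/T$. Together with (P2), this gives $|\langle\alpha_1\hat w_x,\varphi\rangle_p|\le\varepsilon\mathcal N/T$.
* Integration by parts and $|u_{2,x}|\le Cx/T$ give
$$|\langle c_2\,x\hat v,\varphi\rangle_p|=\Big|\int xu_{2,x}\big(\hat v\varphi\, x^{p+1}e^{-x^2/4}\big)_x\,dx\Big|\le\frac CT\|\hat v\|_{p+2}.$$
* By (P1), (P2) and dominated convergence, $|(Tc_1-\varphi/4)\varphi|_p\le\varepsilon$. The Gaussian moment identity $\langle\varphi^2,\varphi\rangle_p=8|\varphi|_p^2$ then gives
$$\Big|\langle c_1\hat w,\varphi\rangle_p-\frac{2a}T|\varphi|_p^2\Big|\le\frac{C\mathcal N_\perp+\varepsilon\mathcal N}T.$$

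Adding these bounds proves (7.2). ∎

## 8. Proof of Theorem 1

*Stable modes.* Put
$$Q=|w_-|_p^2+|\hat v|_{p+2}^2,\qquad Q_1=\|w_-\|_p^2+\|\hat v\|_{p+2}^2\ge Q.$$
The spectral gap $|\partial_xw_-|_p^2\ge2|w_-|_p^2$ and (7.1) give
$$Q'\le-\tfrac23Q_1+\varepsilon(\mathcal N+[\mathcal N])\mathcal N .$$
Since $Q$ is bounded, integration from $-\infty$ gives $Q\le\varepsilon[\mathcal N]^2$. Integrating over unit intervals then gives $[\sqrt{Q_1}]\le\varepsilon[\mathcal N]$.

*Unstable mode.* By (7.1), $|a_+'-a_+|\le\varepsilon(\mathcal N+[\mathcal N])$. Since $a_+(\tau_0)=0$,
$$|a_+(\tau)|\le\varepsilon\int_\tau^{\tau_0}e^{\tau-s}(\mathcal N+[\mathcal N])\,ds\le\varepsilon[\mathcal N].$$
Together with the previous step, this gives $[\mathcal N_\perp]\le\varepsilon[\mathcal N]$.

*Neutral mode.* Recall that $dT/d\tau=-1$. By (7.2) and the bound just proved, $(T^2a)'=Tf$ for a function $f$ with $[f]\le\varepsilon[\mathcal N]$. Since $a(\tau_0)=0$,
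$$|a(\tau)|\le\frac1T\int_\tau^{\tau_0}|f|\,ds\le\frac{T-T_0+1}T[f]\le\varepsilon[\mathcal N].$$

*Conclusion.* We have shown that $[\mathcal N]\le\varepsilon[\mathcal N]$. Choose $\delta$ and $\tau_0$ so that $\varepsilon<1$. Since $[\mathcal N]$ is finite, $\mathcal N\equiv0$. Thus $u_1=u_2$ and $U_1=U_2$ on $x\le\sigma_3\sqrt T$.

Propositions 8 and 9 now give $\mathcal S\equiv\mathcal E\equiv0$. With (5.2), it follows that $V_1=V_2$ and $F_1=F_2$ on $G\le6\theta\sqrt{|t|}$.

These two regions overlap and cover the manifold. The radial part of the metric is $dF^2/U$ in the first and $V^2dG^2$ in the second. So $g_1$ and $g_2$ have the same profiles $F(z,t)$ and $G(z,t)$ for $\tau\le\tau_0$.

In both flows, points move by the same equation $\dot z=-J$. The resulting isometry is therefore independent of time. Forward uniqueness of the Ricci flow on a closed manifold completes the proof. ∎

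## 9. Proof of Corollary 2

By Theorem 1 and the last statement of (A), it remains to show that a symmetric $k$-oval exists. It is remarked in [DDSZ] that the constructions of [Bu, Ha] extend to all dimensions. For completeness we give a proof along those lines.

Let $\vartheta$ be smooth and nondecreasing, with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta(s)=s$ near $\pi/2$. For large $L$, define a metric (1.1) with $d=L+\pi/2$ by
$$F_z=\cos\vartheta(z-L),\qquad G_z=-\sin\vartheta(z-L),\qquad F(0)=G(d)=0.$$
Its curvature operator is nonnegative, and positive near $z=d$. Uniformly in $L$, its curvature is bounded and the volumes of unit balls are bounded below.

By the strong maximum principle and [BW], the Ricci flow from this metric shrinks to a round point. By (3.1) at $z=0$, the extinction time is uniformly bounded. By Perelman's noncollapsing theorem [Pe], the flows are uniformly noncollapsed below a fixed scale.

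Let $\ell(t)=\min(\max F,\max G)$. The ratio $d/\ell$ is initially large and tends to $\pi/2$ at extinction. Let $t_L$ be the first time at which $d=3\ell$, and put $\ell_L=\ell(t_L)$. The uniform short-time curvature bound gives $t_L\ge c>0$.

At time $t_L$ the diameter is at most $C\ell_L$. By concavity, the volume is at least $c\ell_L^n$. We now use [Pe, Corollary 11.6]: if $\mathrm{Rm}\ge0$ on $[t-\rho^2,t]$ and $\operatorname{vol}B_t(o,\rho)\ge c\rho^n$, then $R(o,t)\le C(n,c)\rho^{-2}$. With volume comparison, it gives $R\le C\ell_L^{-2}$ at time $t_L$.

By Hamilton's Harnack inequality, $tR$ is nondecreasing. Together with the short-time bound, this gives $R\le C\ell_L^{-2}$ on $[0,t_L]$. Hence $L\le3\ell_L\exp(C\ell_L^{-2})$. Since $\ell_L$ is bounded, this forces $\ell_L\to0$.

Shift $t_L$ to $0$ and rescale by $\ell_L^{-2}$. By Hamilton's compactness theorem, a subsequence converges to a $\kappa$-solution on $S^n$ of the form (1.1). It has $d=3\ell$ at time $0$, so it is not round. If $p=1$, it is a symmetric $k$-oval by (A).

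Suppose $p\ge2$. Wherever $b+P\le1$, (2.2) and concavity give
$$\Box(b+P)\ge\frac b{F^2}\big((p-1)(1-b^2)-pbP\big)+\frac P{G^2}\big((q-1)(1-P^2)-qbP\big)\ge0 .$$
Initially $b+P\ge1$, and $b+P=1$ at both ends. So $b+P\ge1$ is preserved, and integration gives $d\le\max F+\max G$.

For $t\le t_L$ we have $d\ge3\ell$, so $\max F\ne\max G$. By continuity, $\max F>\max G$ on $[0,t_L]$. The limit therefore has $\max F\ge\max G$ at all negative times. In the second alternative of (A), however, $\max G/\max F\to\infty$ as $t\to-\infty$. So the limit is a symmetric $k$-oval. ∎
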